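\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ee}{\mathbb{E}}
\DeclareMathOperator{\di}{diam}
\DeclareMathOperator{\cdim}{Cdim}

\begin{document}

\title[Conformal dimension of products]
{Conformal dimension of products of metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conformal dimension of a metric space is the infimum of the Hausdorff dimensions of its quasi-symmetric images.
We prove that the conformal dimension of a product of two complete metric spaces is at least the sum of the conformal dimensions of the factors.
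No doubling, regularity or connectedness assumption is needed.
We also construct compact subsets of the line of Hausdorff dimension less than one whose product is minimal and has conformal dimension at least one.
This answers two questions of Hakobyan.
As a consequence, we determine all the triples that occur as the conformal dimensions of two complete metric spaces and their product.
\end{abstract}
\maketitle

\section{Introduction}
The conformal dimension was introduced by Pansu \cite{P}, and it is a basic invariant in the study of fractals and of boundaries of hyperbolic spaces (see e.g., \cite{H,MT}).
Let $d$ and $\rho$ be metrics on a set $X$, and let $\eta$ be a self-homeomorphism of $[0,\infty)$.
We call $\rho$ \emph{$\eta$-quasi-symmetric to $d$} if
\[
\frac{\rho(x,y)}{\rho(x,z)}\le \eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
whenever $x\neq z$.
The \emph{conformal dimension} $\cdim X$ of $(X,d)$ is the infimum of the Hausdorff dimensions $\dim_H(X,\rho)$ over all such $\rho$ and $\eta$.
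The space is \emph{minimal} if $\cdim X=\dim_HX$.
Kovalev \cite{K} has shown that $\dim_HX<1$ implies $\cdim X=0$, so the conformal dimension takes its values in $\{0\}\cup[1,\infty]$.

This paper concerns the conformal dimension of a product $X\times Y$, which always carries the maximum metric.
The Hausdorff dimension satisfies $\dim_H(X\times Y)\ge\dim_HX+\dim_HY$ (see e.g., \cite{Ho}).
This does not pass to the conformal dimension in a formal way, because a quasi-symmetric deformation of a product is usually far from any product metric.

The earlier lower bounds concern special factors.
Bishop and Tyson \cite{BT} have proven that $[0,1]\times Y$ is minimal for every compact $Y\subset\rr^n$.
Hakobyan \cite{Ha} has replaced $[0,1]$ by minimal subsets of $\rr$ carrying a measure of almost linear growth, and his criterion has been localized by Binder, Hakobyan and Li \cite{BHL}.
Anttila and Eriksson-Bique \cite{AE} have studied the Ahlfors regular conformal dimension of products of self-similar spaces by means of $p$-energies.
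These arguments rely on reference measures with controlled growth.
As far as we know, the analogue of the product inequality has not been available even for compact subsets of Euclidean spaces.

Our main result establishes it for all complete spaces.

\begin{thm}\label{thm:main}
For all non-empty complete metric spaces $X$ and $Y$, we have
\[
\cdim(X\times Y)\ge \cdim X+\cdim Y.
\]
\end{thm}

Let $\dim_P$ denote the packing dimension.
Since $\dim_H(X\times Y)\le\dim_HX+\dim_PY$ (\cite{Ho}), we obtain:

\begin{cor}
Let $X$ and $Y$ be complete separable minimal spaces with $\dim_HY=\dim_PY$.
Then $X\times Y$ is minimal.
\end{cor}

For instance, the graph of Brownian motion is almost surely minimal \cite{BHL}, and hence a product of $k$ Brownian graphs almost surely has conformal dimension $3k/2$.

The proof of Theorem \ref{thm:main} runs as follows.
For an exponent $p$, we assign to each small set $A\subset X$ a number $V_p(A)$.
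It is the least $p$-dimensional content that can be reached by deforming $A$ one scale at a time.
If $V_p$ vanishes identically, then the local deformations can be glued together, and $\cdim X\le p$.
A deformation of $X\times Y$ gives at each place and scale a matrix of weights, whose columns deform $X$ and whose rows deform $Y$.
An elementary inequality for such matrices bounds $V_p(A)V_q(B)$ by a $(p+q)$-dimensional content of $A\times B$.
The lack of the doubling property is overcome by random partitions, and the lack of uniform perfectness by a factor recording the gaps of the space.

We next turn to the opposite direction.
In the introduction of \cite{Ha}, Hakobyan has asked whether a minimal product must have a minimal factor, and whether there are sets $X$ and $Y$ of dimension less than one with $\cdim(X\times Y)\ge1$.
The following theorem answers the first question negatively (take $m\ge2$), and the second affirmatively.

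\begin{thm}\label{thm:line}
Let $m\ge1$ be an integer, and put $\alpha=\log m/\log(2m)$.
There exist compact sets $X,Y\subset\rr$ with $\dim_HX=\dim_HY=\alpha$ and $\cdim X=\cdim Y=0$ such that
\[
\cdim(X\times Y)=\dim_H(X\times Y)=1+\alpha.
\]
\end{thm}

The value $1+\alpha$ is the largest possible for subsets of $\rr$ of dimension $\alpha$.
The same construction shows that Theorem \ref{thm:main} fails for the conformal Assouad dimension (Proposition \ref{prop:assouad}).
It also shows that Theorem \ref{thm:main} and Kovalev's theorem are the only restrictions on the three conformal dimensions.

\begin{thm}\label{thm:range}
For $(a,b,c)\in[0,\infty]^3$, there exist non-empty complete metric spaces $X$ and $Y$ with
\[
\cdim X=a,\quad \cdim Y=b,\quad \cdim(X\times Y)=c
\]
if and only if $a,b,c\in\{0\}\cup[1,\infty]$ and $c\ge a+b$.
In this case $X$ and $Y$ can be chosen compact.
\end{thm}

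The paper is arranged as follows.
Section \ref{sec:pre} collects notation and basic facts.
In Section \ref{sec:metric}, we construct metrics from weights.
In Section \ref{sec:tree}, we define $V_p$ and relate it to the conformal dimension.
Section \ref{sec:random} provides the random partitions.
Theorems \ref{thm:main}, \ref{thm:line} and \ref{thm:range} are proven in Sections \ref{sec:main}, \ref{sec:cantor} and \ref{sec:range}, respectively.

\section{Preliminaries}\label{sec:pre}
\subsection{Metric Spaces}
The original metric of every space is written $d$.
We write $B(x,r)$ for the closed ball, and put $N(A,r)=\bigcup_{x\in A}B(x,r)$.
Balls and diameters refer to $d$ unless another metric appears as a subscript.
An \emph{$r$-chain} is a finite sequence whose consecutive points are at distance at most $r$.

Let $\rho$ be $\eta$-quasi-symmetric to $d$.
If $F$ is bounded, $z\in F$, and $z'\neq z$ is any point of the space, then the definition gives
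\begin{equation}\label{eq:qs}
\di_\rho F\le 2\eta\left(\frac{\di F}{d(z,z')}\right)\rho(z,z').
\end{equation}

\subsection{Dimensions}
We write $\mathcal{H}^s$ for the Hausdorff measure.
A set is $\mathcal{H}^s$-null if and only if it has countable covers $\{F_i\}$ with $\sum_i(\di F_i)^s$ arbitrarily small.
A space of finite Hausdorff dimension is separable.
The conformal dimension does not increase on passing to a subspace.
A compact space is \emph{$\alpha$-regular} if it carries a Borel measure giving every ball of radius $r\le1$ a mass comparable to $r^\alpha$.
Its Hausdorff, packing and Assouad dimensions are then equal to $\alpha$.

\subsection{An Inequality for Matrices}
The next lemma is the one-scale form of Theorem \ref{thm:main}.

\begin{lem}\label{lem:matrix}
Let $p,q>0$, and let $i$ and $j$ run over non-empty countable sets.
Let $a,b,a_i,b_j\in[0,\infty)$, and let $\sigma_{ij}$ be numbers with $\inf\sigma_{ij}>0$.
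Assume that $\sum_i\sigma_{ij}^pa_i\ge a$ for every $j$, and that $\sum_j\sigma_{ij}^qb_j\ge b$ for every $i$.
Then
\[
\sum_{i,j}\sigma_{ij}^{p+q}a_ib_j\ge ab.
\]
\end{lem}
\begin{proof}
We may assume $a=b=1$.
Then $S=\sum_ia_i$ and $T=\sum_jb_j$ are positive.
If one of them is infinite, then so is the double sum.
Otherwise, Jensen's inequality gives $\sum_i\sigma_{ij}^{p+q}a_i\ge S^{-q/p}$ for every $j$.
Hence the double sum is at least $TS^{-q/p}$, and by symmetry it is at least $ST^{-p/q}$.
Since $(TS^{-q/p})^p(ST^{-p/q})^q=1$, one of these two numbers is at least $1$.
\end{proof}

\section{Metrics from Weights}\label{sec:metric}
The construction of quasi-symmetric metrics from weights that are admissible for chains crossing annuli has been developed by Carrasco Piaggio \cite{C}.
It has been applied to the conformal Hausdorff dimension by Eriksson-Bique \cite{E}, and to non-doubling spaces by Miller and Tian \cite{MiT} and by Qiu and Wang \cite{QW}.
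We need a version that allows arbitrarily strong contraction across large gaps, and we give a full proof.

\begin{df}\label{def:para}
A \emph{system of parameters} consists of numbers
\[
K\ge60,\quad 0<\tau\le\theta\le\frac12,\quad 0<\lambda\le\min\left\{\frac{\theta}{4},\frac1{2K}\right\},
\]
and a non-decreasing function $\psi:[0,\infty]\to[0,1]$ which is positive on $(0,\infty]$ and equal to $1$ on $[1,\infty]$.
We put $t_n=\lambda^n$ for $n\in\zz$.
\end{df}

In this section and the next one, we fix a system of parameters and a non-empty separable metric space $X$.

Let $C_n(x)$ be the set of all points joined to $x$ by a $t_n$-chain.
We define
\[
\gamma_n(x)=\psi\left(\frac{\di C_n(x)}{t_n}\right)\quad(n\ge1),\qquad
g_n(x)=\prod_{1\le k<n}\gamma_k(x)\quad(n\ge0).
\]
Note that $g_n(x)=g_n(y)$ whenever $d(x,y)\le t_{n-1}$.

\begin{df}
An \emph{$n$-crossing} is a $2t_{n+1}$-chain $z_0,\dots,z_m$ contained in $B(z_0,t_n)$ with $d(z_0,z_m)\ge t_n/2$.
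\end{df}

Every $n$-crossing satisfies $m\ge1/(4\lambda)$, and hence
\begin{equation}\label{eq:const}
m\theta\ge1.
\end{equation}

\begin{prop}\label{prop:metric}
For $n\ge1$, let $s_n:X\to[\tau,\theta]$ be a $(1/t_n)$-Lipschitz function.
Assume that for all $n\ge0$ and all $n$-crossings $z_0,\dots,z_m$ we have
\begin{equation}\label{eq:adm}
\sum_{i=0}^{m-1}\ \inf_{B(z_i,2t_{n+1})}s_{n+1}\ge1.
\end{equation}
Put $\omega_n=g_ns_1\cdots s_n$ for $n\ge0$.
Then there exist a metric $D$ quasi-symmetric to $d$ and a constant $C_0$ such that $D(x,y)\le C_0\omega_n(x)$ whenever $d(x,y)\le t_{n-1}$.
\end{prop}
\begin{proof}
For $n\le0$, put $s_n=\theta$, $\gamma_n=1$ and $\omega_n=\theta^n$.
Then for every $n\in\zz$ we have
\[
\omega_{n+1}=\gamma_ns_{n+1}\omega_n\le\theta\omega_n,
\]
and \eqref{eq:adm} holds for every $n\in\zz$ by \eqref{eq:const}.
The function $\log s_k$ is $1/(\tau t_k)$-Lipschitz.
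Summing over $k\le n$ and putting $H=e^{4/\tau}$, we obtain
\begin{equation}\label{eq:harnack}
\omega_n(y)\le H\omega_n(x)\quad\text{if $d(x,y)\le2t_n$.}
\end{equation}

For $x\neq y$, let $n(x,y)$ be the integer $n$ with $t_{n+1}<d(x,y)\le t_n$.
For this $n$ and every $j\le n$, we have $y\in C_j(x)$, and hence $\gamma_j(x)\ge\psi(\lambda^{n+1-j})$.
Put $c_l=\prod_{i=1}^l\tau\psi(\lambda^i)>0$.
Then
\begin{equation}\label{eq:lower}
\omega_{n+1}(x)\ge c_{n+1-k}\,\omega_k(x)\quad\text{for $k\le n=n(x,y)$.}
\end{equation}
Taking $k$ negative, we see that $\omega_{n+1}(x)>0$.

Define $\kappa(x,y)=\max\{\omega_n(x),\omega_n(y)\}$ with $n=n(x,y)$, and $\kappa(x,x)=0$.
By the \emph{length} of a sequence $x_0,\dots,x_M$ we mean $\sum_{j=1}^M\kappa(x_{j-1},x_j)$.
Let $D(x,y)$ be the infimum of the lengths of finite sequences from $x$ to $y$.

\begin{clm}\label{clm:length}
For every $n\in\zz$, a sequence $x_0,\dots,x_M$ which is not contained in $B(x_0,t_n)$ has length at least
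$\omega_n^*(x_0):=\inf_{B(x_0,2t_n)}\omega_n$.
\end{clm}
\begin{proof}
We use induction on $M$, for all $n$ simultaneously.
We may assume that $x_M$ is the first point outside $B(x_0,t_n)$.
If $d(x_{j-1},x_j)>t_{n+1}$ for some $j$, then
$\kappa(x_{j-1},x_j)\ge\omega_n(x_{j-1})\ge\omega_n^*(x_0)$.
This includes the case $M=1$.

Otherwise, the sequence is a $t_{n+1}$-chain.
Then $x_M\in C_n(x_0)$, and so $\gamma_n=1$ on $C_n(x_0)$.
Put $j_0=0$.
As long as possible, let $j_{i+1}$ be the least $j$ with $j_i<j<M$ and $d(x_{j_i},x_j)>t_{n+1}$.
This gives points $z_i=x_{j_i}$, $0\le i\le m$, with $d(z_m,x_M)\le2t_{n+1}$.
They form an $n$-crossing.
Each ball $B(z_i,2t_{n+1})$ lies in $B(x_0,2t_n)\cap C_n(x_0)$.
We apply the induction hypothesis, with $n+1$ in place of $n$, to the part of the sequence from $z_i$ to $z_{i+1}$.
By \eqref{eq:adm}, the total length is at least
\[
\sum_{i=0}^{m-1}\omega_{n+1}^*(z_i)\ge
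\omega_n^*(x_0)\sum_{i=0}^{m-1}\inf_{B(z_i,2t_{n+1})}s_{n+1}\ge\omega_n^*(x_0).\qedhere
\]
\end{proof}

Let $n=n(x,y)$.
Claim \ref{clm:length} gives $D(x,y)\ge\omega_{n+1}^*(x)$.
By \eqref{eq:harnack} and \eqref{eq:lower},
\begin{equation}\label{eq:compare}
0<c_1H^{-1}\omega_n(x)\le D(x,y)\le H\omega_n(x)\le Hc_1^{-1}\omega_{n+1}(x).
\end{equation}
Thus $D$ is a metric, and the required upper bound holds with $C_0=H/c_1$.

Finally, take $y,z\neq x$, and put $l=n(x,y)-n(x,z)$.
By \eqref{eq:lower} and \eqref{eq:compare}, we have
$D(x,y)/D(x,z)\le H^2c_1^{-1}f(l)$,
where $f(l)=\theta^l$ for $l\ge0$ and $f(l)=1/c_{1-l}$ for $l<0$.
The function $f$ is non-increasing and tends to $0$ as $l\to\infty$, while $d(x,y)/d(x,z)>\lambda^{l+1}$.
Therefore $D$ is quasi-symmetric to $d$.
\end{proof}

\section{Refinement Trees}\label{sec:tree}
We now define the numbers $V_p(A)$, and show that their vanishing bounds the conformal dimension.

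\begin{df}
A \emph{piece of level $n\ge0$} is a non-empty set $A\subset X$ with $\di A\le Kt_n$.
The level is regarded as a part of the data.
We put $\widehat A=N(A,7t_n)$.
A family of pieces of level $n$ is \emph{locally finite} if every ball of radius $7t_n$ meets only finitely many of them.
\end{df}

Since $\di\widehat A\le t_{n-1}$, the function $g_n$ is constant on $\widehat A$.
We write $g(A)$ for its value.

\begin{df}
A \emph{refinement} of a piece $A$ of level $n$ is a countable, locally finite family of disjoint pieces $A_i$ of level $n+1$, together with weights $\sigma_i\in[\tau,\theta]$, satisfying the following:
\begin{enumerate}
\item the sets $A_i$ cover $N(A,6t_n)$, and each of them meets $N(A,6t_n)$;
\item every $n$-crossing $z_0,\dots,z_m$ contained in $N(A,6t_n)$ satisfies $\sum_{k=0}^{m-1}\sigma(z_k)\ge1$, where $\sigma(z)=\sigma_i$ for $z\in A_i$.
\end{enumerate}
\end{df}

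Since $(K+10)\lambda\le1$, every refinement satisfies
\begin{equation}\label{eq:nest}
\widehat{A_i}\subset N(A_i,10t_{n+1})\subset\widehat A.
\end{equation}

\begin{rmk}\label{rmk:exist}
For a dense sequence $(x_i)$, the non-empty sets of the form
$B(x_i,8t_n)\setminus\bigcup_{j<i}B(x_j,8t_n)$
partition $X$ into pieces of level $n$.
This partition is locally finite, because every ball of radius $7t_n$ lies in some $B(x_i,8t_n)$.
Hence by \eqref{eq:const} every piece has a refinement, with all weights equal to $\theta$.
\end{rmk}

\begin{df}
A \emph{refinement tree} is a rooted tree in which every vertex $v$ carries a piece $A_v$, every vertex other than the root carries a weight $\sigma_v$, and the children of each vertex $v$ which is not a leaf form a refinement of $A_v$.
Let $w(v)$ be the product of the weights on the path from the root to $v$; for the root it is $1$.
For $p>0$ and a piece $A$, we define
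\[
V_p(A)=\inf\sum_{\text{$v$ a leaf}}\bigl(w(v)g(A_v)\bigr)^p,
\]
where the infimum is over all refinement trees with root $A$ and without infinite branches.
\end{df}

The tree with one vertex gives $V_p(A)\le g(A)^p\le1$.
By attaching almost optimal trees to the members of a refinement $\{(A_i,\sigma_i)\}$ of $A$, we obtain
\begin{equation}\label{eq:bellman}
V_p(A)\le\sum_i\sigma_i^pV_p(A_i).
\end{equation}

\begin{prop}\label{prop:glue}
Assume that for infinitely many $n$ the function $V_p$ vanishes on all pieces of level $n$.
Then $\cdim X\le p$.
\end{prop}
\begin{proof}
By \eqref{eq:bellman} and Remark \ref{rmk:exist}, the function $V_p$ vanishes on all pieces.

We first build a forest of refinement trees.
Its set $S_0$ of roots is a countable, locally finite partition of $X$ into pieces of level $0$.
Given $S_{j-1}$, refine each of its members once.
To each of the countably many children, attach a refinement tree without infinite branches, in such a way that the set $S_j$ of all the new leaves satisfies
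\begin{equation}\label{eq:cut}
\sum_{v\in S_j}\bigl(w(v)g(A_v)\bigr)^p\le2^{-j}.
\end{equation}
The resulting forest has no leaves, and every infinite branch from a root meets every $S_j$.
By \eqref{eq:nest} and induction on the level, each point of $X$ lies in $\widehat{A_v}$ for only finitely many vertices $v$ of any given level.

Different vertices may prescribe different weights at the same point, and we follow the largest one.
More precisely, we inductively define functions $s_n$, and vertices $v_n(x)$ of level $n$ for $x\in X$, such that
\begin{equation}\label{eq:ind}
x\in N(A_{v_n(x)},5t_n),\qquad s_1\cdots s_n\le w(v_n(x))\ \text{ on }B(x,2t_n).
\end{equation}
Let $v_0(x)$ be the root containing $x$.
Suppose that level $n$ has been treated.
For every $x'\in X$, the children of $v_n(x')$ cover $B(x',t_n)$.
Let $\mathcal{C}$ be the set of all pairs $(z,c)$ such that, for some $x'\in X$, the vertex $c$ is a child of $v_n(x')$ and $z\in A_c\cap B(x',t_n)$.
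Put
\[
s_{n+1}(x)=\sup_{(z,c)\in\mathcal{C}}
\left(\sigma_c-\max\left\{0,\frac{d(x,z)}{t_{n+1}}-2\right\}\right).
\]
Every point of $X$ occurs as the first entry of a pair.
Hence $s_{n+1}$ takes values in $[\tau,\theta]$.
It is $(1/t_{n+1})$-Lipschitz, and $s_{n+1}\ge\sigma_c$ on $B(z,2t_{n+1})$ for all $(z,c)\in\mathcal{C}$.
An $n$-crossing starting at $z_0$ lies in $B(z_0,t_n)\subset N(A_{v_n(z_0)},6t_n)$.
Using the children of $v_n(z_0)$, we obtain \eqref{eq:adm}.

For $x\in X$, the pairs $(z,c)\in\mathcal{C}$ with $d(x,z)\le5t_{n+1}$ involve only finitely many vertices $c$.
Choose such a pair with $\sigma_c$ maximal, and put $v_{n+1}(x)=c$.
A pair $(z',c')$ with $d(y,z')\ge3t_{n+1}$ gives a negative term in the definition of $s_{n+1}(y)$.
Therefore $s_{n+1}\le\sigma_c$ on $B(x,2t_{n+1})$.
Moreover,
\begin{equation}\label{eq:parent}
\text{the parent of $c$ is $v_n(x')$, where } B(x,2t_{n+1})\subset B(x',2t_n),
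\end{equation}
because $d(x,x')\le t_n+5t_{n+1}$ for the point $x'$ associated with $(z,c)$.
This proves \eqref{eq:ind} for $n+1$.

Let $D$ be the metric given by Proposition \ref{prop:metric}.
For a vertex $v$ of level $n$, let $U_v$ be the union of the balls $B(x,2t_n)$ over all $x$ with $v_n(x)=v$.
By \eqref{eq:ind}, we have $U_v\subset\widehat{A_v}$, and $\omega_n\le w(v)g(A_v)$ on $U_v$.
Hence
\[
\di_DU_v\le C_0w(v)g(A_v).
\]
Fix $x\in X$.
The set of vertices $v$ with $x\in U_v$ is finite and non-empty at each level, and by \eqref{eq:parent} it is closed under taking parents.
By K\"onig's lemma, it contains an infinite branch from a root, and thus it meets every $S_j$.
Therefore $\{U_v\}_{v\in S_j}$ covers $X$ for each $j$.
By \eqref{eq:cut}, we conclude that $\mathcal{H}^p(X,D)=0$.
\end{proof}

\section{Random Partitions}\label{sec:random}
A refinement has to cover a neighborhood of a piece, and so overlaps accumulate along a refinement tree.
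The following lemma controls them without the doubling property.
It is a variant of the random partition of Calinescu, Karloff and Rabani \cite{CKR}.
The use of local growth ratios that telescope over the scales comes from \cite{FRT,MN}.
Random partitions adapted to a measure are also used in \cite{QW}, for the conformal dimension of measures.

\begin{lem}\label{lem:random}
Let $J\ge1$ be an integer, $K=60J$, and $t>0$.
Let $\mu$ be a probability measure on a metric space $X$ which is concentrated on a countable dense set of atoms.
Then there exists a random countable partition of $X$ into sets of diameter at most $Kt$ with the following properties, where $M(x)$ is the number of its members meeting $B(x,7t)$:
\begin{enumerate}
\item almost surely, $M(x)<\infty$ for all $x\in X$;
\item for every $x\in X$ we have
\[
\ee M(x)\le J\left(\frac{\mu(B(x,Kt))}{\mu(B(x,t))}\right)^{1/J}.
\]
\end{enumerate}
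\end{lem}
\begin{proof}
Put $B_j(y)=B(y,(30j+15)t)$.
For each $y\in X$, choose $j=j(y)\in\{1,\dots,J\}$ with
\begin{equation}\label{eq:shell}
\frac{\mu(B_j(y))}{\mu(B_{j-1}(y))}\le\left(\frac{\mu(B_J(y))}{\mu(B_0(y))}\right)^{1/J}.
\end{equation}
Let $\xi_1,\xi_2,\dots$ be independent points with law $\mu$.
They are almost surely dense.
Let $i(y)$ be the least $i$ with $d(y,\xi_i)\le30j(y)t$.
We partition $X$ into the fibers of the map $y\mapsto(j(y),i(y))$.
They have diameter at most $Kt$.
The fiber over $(j,i)$ depends only on the discrete variables $\xi_1,\dots,\xi_i$, and so $M(x)$ is measurable.

Fix $x$ and $j$, and suppose that some $y\in B(x,7t)$ has $j(y)=j$.
Fix such a point $y$.
If the fiber over $(j,i)$ meets $B(x,7t)\subset B(y,14t)$, then $\xi_i\in B_j(y)$, and none of $\xi_1,\dots,\xi_{i-1}$ lies in $B_{j-1}(y)$.
For a dense sequence there are only finitely many such $i$, which proves (1).
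Their expected number is
\[
\sum_{i\ge1}\bigl(1-\mu(B_{j-1}(y))\bigr)^{i-1}\mu(B_j(y))=\frac{\mu(B_j(y))}{\mu(B_{j-1}(y))}.
\]
We have $B(x,t)\subset B_0(y)$ and $B_J(y)\subset B(x,Kt)$.
Using \eqref{eq:shell} and summing over $j$, we obtain (2).
\end{proof}

\section{Superadditivity of the Conformal Dimension}\label{sec:main}
Let $X$ and $Y$ be non-empty complete metric spaces, and put $Z=X\times Y$.
Let $p,q>0$ and $u=p+q$.
Until the proof of Theorem \ref{thm:main}, we assume that $\rho$ is a metric on $Z$ which is $\eta$-quasi-symmetric to $d$, and that $\mathcal{H}^s(Z,\rho)=0$ for some $s\in(0,u)$.
In particular, $X$ and $Y$ are separable.

\subsection{Choice of Parameters}
Take an integer $J\ge1$ with $s':=s(1+2/J)<u$.
Put $K=60J$ and $C=\max\{1,2\eta(4K)\}$.
Choose first $\theta\in(0,1/2]$, and then $\lambda$ as in Definition \ref{def:para}, so small that
\begin{equation}\label{eq:choice}
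\theta^{u-s'}C^{s'}\le J^{-2},\qquad 2C\eta(8K\lambda)\le\theta.
\end{equation}
Define $\varphi(0)=0$ and
\[
\varphi(\delta)=\left(2\eta\left(\frac{6K}{\lambda\min\{\delta,1\}}\right)\right)^{-1}\quad(0<\delta\le\infty).
\]
Put $\psi=\varphi/\varphi(1)$ and $\tau=\min\{\theta,\varphi(1)\}$.
We use this system of parameters for both $X$ and $Y$.
For $z=(x,y)$ and $n\ge1$, we put $\gamma_n(z)=\max\{\gamma_n(x),\gamma_n(y)\}$.

\subsection{Weights of Rectangles}
A \emph{rectangle of level $n$} is a product $R=A\times B$ of pieces $A\subset X$ and $B\subset Y$ of level $n$.
We put
\[
\widehat R=N(R,7t_n),\quad \widetilde R=N(R,9t_n),\quad h(R)=\di_\rho\widetilde R.
\]
Note that $\di\widetilde R\le2Kt_n$, and that $h(R)$ is finite by \eqref{eq:qs}.

Suppose that countable, locally finite partitions of $X$ and $Y$ into pieces of level $n+1$ are given.
Let $A_i$ and $B_j$ be their members meeting $N(A,6t_n)$ and $N(B,6t_n)$, respectively.
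We call $R_{ij}=A_i\times B_j$ the \emph{children} of $R$, and give them the weights
\[
\sigma_{ij}=\max\left\{\tau,\min\left\{\theta,\frac{Ch(R_{ij})}{h(R)}\right\}\right\},
\]
where $0/0=0$.
As in \eqref{eq:nest}, we have
\begin{equation}\label{eq:nest2}
\widehat{R_{ij}}\subset\widetilde{R_{ij}}\subset N(R_{ij},10t_{n+1})\subset\widehat R.
\end{equation}

\begin{lem}\label{lem:step}
We have $V_p(A)V_q(B)\le\sum_{i,j}\sigma_{ij}^uV_p(A_i)V_q(B_j)$.
\end{lem}
\begin{proof}
By \eqref{eq:bellman}, Lemma \ref{lem:matrix} and symmetry, it suffices to show that for each fixed $j$ the family $\{(A_i,\sigma_{ij})\}_i$ is a refinement of $A$.

Let $x_0,\dots,x_m$ be an $n$-crossing in $N(A,6t_n)$.
Take $y\in B_j$, put $z_k=(x_k,y)$, and let $R_k$ be the child containing $z_k$.
All the points $z_k$ lie in $\widetilde R$, so $h(R)>0$.
Since $z_{k+1}\in\widetilde{R_k}$, the inequality \eqref{eq:qs} gives
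\[
h(R)\le2\eta(4K)\rho(z_0,z_m)\le C\sum_{k=0}^{m-1}h(R_k).
\]
For each $k$, one of $z_0$ and $z_m$ is at distance at least $t_n/4$ from $z_k$.
Hence \eqref{eq:qs} also gives $h(R_k)\le2\eta(8K\lambda)h(R)$.
By \eqref{eq:choice}, we have $Ch(R_k)/h(R)\le\theta$, so the weight of $R_k$ is at least $Ch(R_k)/h(R)$.
Therefore the weights of $R_0,\dots,R_{m-1}$ have sum at least $1$.
\end{proof}

The next lemma shows that the gap factor compensates for the truncation of the weights at $\tau$.

\begin{lem}\label{lem:gap}
For every $z\in\widehat{R_{ij}}$ we have
$\sigma_{ij}\gamma_{n+1}(z)h(R)\le Ch(R_{ij})$.
\end{lem}
\begin{proof}
Since $\gamma_{n+1}\le1\le C$, it suffices to prove $\tau\gamma_{n+1}(z)h(R)\le h(R_{ij})$.
Write $z=(x,y)$, and put $\delta=\di C_{n+1}(x)/t_{n+1}$.
By symmetry, we may assume $\gamma_{n+1}(z)=\psi(\delta)$.
Since $\psi(0)=0$, we may also assume $\delta>0$.

There exists $x'\in X$ with
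\[
\tfrac13\min\{\delta,1\}\,t_{n+1}\le d(x,x')\le2t_{n+1}.
\]
This is clear if $C_{n+1}(x)\subset B(x,t_{n+1})$.
Otherwise, some $t_{n+1}$-chain from $x$ leaves this ball, and we take its first point outside the ball.
The point $z'=(x',y)$ lies in $\widetilde{R_{ij}}$.
Applying \eqref{eq:qs} to $\widetilde R$, we obtain
$\varphi(\delta)h(R)\le\rho(z,z')\le h(R_{ij})$.
The lemma follows from $\tau\psi\le\varphi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The main step is the following:

\begin{prop}\label{prop:zero}
For every rectangle $R_0=A\times B$ we have $V_p(A)V_q(B)=0$.
\end{prop}
\begin{proof}
Let $n_0$ be the level of $R_0$.
If $h(R_0)=0$, then $N(A,9t_{n_0})$ is a single point.
This point with the weight $\theta$ is a refinement of itself at each level $n\ge n_0$, and so $V_p(A)=0$.
We now assume $h(R_0)>0$.
Put $C_1=2\eta(4K\lambda^{-3})$, and take any $\epsilon\in(0,1/2)$ with $C_1\epsilon^{1/s}<h(R_0)$.

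\emph{Step 1: stopping levels.}
Cover $\widetilde{R_0}$ by countably many balls $B_\rho(o_i,r_i)$ with $o_i=(x_i,y_i)\in\widetilde{R_0}$, $r_i>0$ and $\sum_ir_i^s<\epsilon$.
Let $N_i$ be the least integer greater than $n_0$ with
\begin{equation}\label{eq:stop}
\di_\rho B(o_i,2Kt_{N_i-1})\le C_1r_i.
\end{equation}
It exists because $d$ and $\rho$ induce the same topology.
Since $B(o_i,2Kt_{n_0})$ contains $\widetilde{R_0}$, we have $N_i\ge n_0+2$.
If $d(o_i,z)>t_{N_i+1}$, then the minimality of $N_i$ and \eqref{eq:qs} give
\[
C_1r_i<\di_\rho B(o_i,2Kt_{N_i-2})\le C_1\rho(o_i,z).
\]
Therefore
\begin{equation}\label{eq:inside}
B_\rho(o_i,r_i)\subset B(o_i,t_{N_i+1}).
\end{equation}
We put $k_i=N_i-n_0$.

\emph{Step 2: partitions.}
Take probability measures $\mu$ on $X$ and $\nu$ on $Y$, concentrated on countable dense sets of atoms, with $\mu(\{x_i\})\ge r_i^s$ and $\nu(\{y_i\})\ge r_i^s$ for all $i$.
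For each $n>n_0$, apply Lemma \ref{lem:random} with $t=t_n$ to $(X,\mu)$ and to $(Y,\nu)$, taking all the partitions independent.
Let $M_n(z)$ be the number of members of the product partition of level $n$ meeting $B(z,7t_n)$, and put
$P_i=\prod_{n=n_0+1}^{N_i}M_n(o_i)$.
Since $Kt_n\le t_{n-1}$, we have
\[
\prod_{n=n_0+1}^{N_i}\frac{\mu(B(x_i,Kt_n))}{\mu(B(x_i,t_n))}
\le\frac1{\mu(B(x_i,t_{N_i}))}\le r_i^{-s},
\]
and similarly for $\nu$.
By independence, $\ee P_i\le J^{2k_i}r_i^{-2s/J}$.
Hence we can fix an outcome in which all the partitions are locally finite and
\begin{equation}\label{eq:outcome}
\sum_iJ^{-2k_i}r_i^{s'}P_i\le\epsilon.
\end{equation}

\emph{Step 3: a tree of rectangles.}
Starting from $R_0$, we repeatedly take children with respect to these partitions.
Rectangles reached along different paths count as different vertices.
We stop at a rectangle $R$, and make it a leaf, if there is an index $i$ such that $R$ has level $N_i$ and $o_i\in\widehat R$.
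We assign one such index to each leaf.

This tree has no infinite branch.
Indeed, suppose that $(R^{n})_{n\ge n_0}$ is one, where $R^n$ has level $n$.
By \eqref{eq:nest2} and the completeness of $Z$, the closures of the sets $\widehat{R^n}$ have a common point $z$.
Then $z\in\widetilde{R^n}$ for all $n$.
In particular, $z\in B_\rho(o_i,r_i)$ for some $i$.
By \eqref{eq:inside} and \eqref{eq:nest2},
\[
o_i\in N(R^{N_i+1},10t_{N_i+1})\subset\widehat{R^{N_i}}.
\]
Thus $R^{N_i}$ is a leaf, a contradiction.

Let $w(v)$ be the product of the weights on the path to a vertex $v=A_v\times B_v$.
By Lemma \ref{lem:step} and well-founded induction, we obtain
\begin{equation}\label{eq:leaves}
V_p(A)V_q(B)\le\sum_{\text{$v$ a leaf}}w(v)^ug(A_v)^pg(B_v)^q.
\end{equation}

\emph{Step 4: the sum over the leaves.}
Let $v$ be a leaf with index $i$, and let $R_0=R^{n_0},\dots,R^{N_i}$ be the path to $v$.
By \eqref{eq:nest2}, we have $o_i\in\widehat{R^n}$ for all these $n$.
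In other words, $R^n$ meets $B(o_i,7t_n)$.
Hence there are at most $P_i$ leaves with index $i$.

Both $g(A_v)=g_{N_i}(x_i)$ and $g(B_v)=g_{N_i}(y_i)$ are at most
$G=\prod_{n_0<n<N_i}\gamma_n(o_i)$.
We apply Lemma \ref{lem:gap} with $z=o_i$ to all the steps of the path except the last one, whose weight is at most $1$.
Since $\widetilde{R^{N_i-1}}\subset B(o_i,2Kt_{N_i-1})$, the inequality \eqref{eq:stop} gives
\[
w(v)G\le C^{k_i}\frac{h(R^{N_i-1})}{h(R_0)}\le C^{k_i}\frac{C_1r_i}{h(R_0)}.
\]
We also have $w(v)G\le\theta^{k_i}$.
Put $C_2=(C_1/h(R_0))^{s'}$.
By \eqref{eq:choice},
\[
(w(v)G)^u\le C_2\bigl(\theta^{u-s'}C^{s'}\bigr)^{k_i}r_i^{s'}\le C_2J^{-2k_i}r_i^{s'}.
\]
From \eqref{eq:outcome} and \eqref{eq:leaves} we deduce $V_p(A)V_q(B)\le C_2\epsilon$.
Neither $C_2$ nor the system of parameters depends on $\epsilon$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
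Suppose that $\cdim Z<\cdim X+\cdim Y$.
Since $X$ and $Y$ embed isometrically into $Z$, both $\cdim X$ and $\cdim Y$ are finite and positive.
Choose $p\in(0,\cdim X)$ and $q\in(0,\cdim Y)$ with $p+q>\cdim Z$.
Then there exist $\rho$ and $s$ as at the beginning of this section.

By Proposition \ref{prop:zero}, for each $n\ge0$, either $V_p$ vanishes on all pieces of $X$ of level $n$, or $V_q$ vanishes on all pieces of $Y$ of level $n$.
One of the two alternatives holds for infinitely many $n$.
Proposition \ref{prop:glue} then gives $\cdim X\le p$ or $\cdim Y\le q$, a contradiction.
\end{proof}

\begin{rmk}
Completeness is used only in Step 3.
We do not know whether it can be omitted.
\end{rmk}

\section{Interlaced Cantor Spaces}\label{sec:cantor}
To prove Theorem \ref{thm:line}, we take a minimal Cantor space and distribute its scales alternately between two factors.
The space $\Lambda$ below is a variant of the kaleidoscope spaces of Ishiki \cite[Section 7]{I}.
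Alternating scales are a classical device for the Hausdorff dimension of products, and they are applied to uniform perfectness in \cite[Section 6]{I}.

\subsection{Minimal Spaces}
Fix an integer $L\ge2$.
Put $T_0=0$ and $T_k=k!$ for $k\ge1$.
Put $\ell_k=L^{-T_k}$ and $n_k=\ell_{k-1}/\ell_k$.
We define
\[
\Lambda=\prod_{k\ge1}\{0,\dots,n_k-1\},\qquad d(x,x')=\sup_k\ell_k|x_k-x_k'|.
\]
The supremum is attained at the first coordinate where $x$ and $x'$ differ.
A \emph{cylinder of generation $k$} is obtained by fixing the first $k$ coordinates.
Its diameter lies in $[\ell_k/2,\ell_k)$, and the uniform product measure gives it the mass $\ell_k$.
A ball of radius $r\in[\ell_k,\ell_{k-1})$ consists of between $r/\ell_k$ and $3r/\ell_k$ such cylinders.
Hence $\Lambda$ is $1$-regular.

\begin{lem}\label{lem:one}
We have $\cdim\Lambda=1$.
\end{lem}
\begin{proof}
Let $\rho$ be $\eta$-quasi-symmetric to $d$, and let $p\in(0,1)$.
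We write $|F|=\di_\rho F$.
A cylinder $Q$ of generation $k-1$ has the children $Q_0,\dots,Q_{n_k-1}$, ordered by the $k$-th coordinate.
We call a union of consecutive children of a cylinder an \emph{interval}.

We first show that if finitely many intervals $I$, each made of children of $Q$, cover $Q$, then
\begin{equation}\label{eq:chain}
\sum|I|\ge c|Q|,\quad\text{where } c=\frac1{2\eta(1)\eta(4)}.
\end{equation}
Choose $z_i\in Q_i$.
Suppose that $Q_i\subset I$ and that $Q_j$ is the last child in $I$, and put $j'=\min\{j+1,n_k-1\}$.
Then $d(z_i,z_{j'})\le2\di I$, and some point of $I$ is at distance at least $\di I/2$ from $z_i$.
Hence $\rho(z_i,z_{j'})\le\eta(4)|I|$.
By such jumps we go from $z_0$ to $z_{n_k-1}$, using each interval at most once.
Since $|Q|\le2\eta(1)\rho(z_0,z_{n_k-1})$ by \eqref{eq:qs}, we obtain \eqref{eq:chain}.

Take $\epsilon\in(0,c/2)$ with $\epsilon^{1-p}\le c/2$.
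By \eqref{eq:qs} and $n_k\to\infty$, there exists $k_0$ such that $|Q_i|\le\epsilon|Q|$ for all cylinders $Q$ of generation at least $k_0$ and all $i$.
We claim that every finite cover of such a cylinder $Q$ by intervals $I\subset Q$ satisfies
\begin{equation}\label{eq:content}
\sum|I|^p\ge(c/2)^p|Q|^p.
\end{equation}
We use induction on the number of intervals.
Call a member of the cover \emph{large} if it is a union of children of $Q$.
If the sum of $|I|$ over the large members is at least $c|Q|/2$, then \eqref{eq:content} follows from $p<1$.
Otherwise, by \eqref{eq:chain}, the children $Q_i$ not met by large members satisfy $\sum|Q_i|\ge c|Q|/2$.
There are at least two of them, and each is covered by the members contained in it.
The induction hypothesis applies to each of them, and
\[
\sum|Q_i|^p\ge(\epsilon|Q|)^{p-1}\sum|Q_i|\ge|Q|^p.
\]
This proves \eqref{eq:content}.

Every non-empty open set $F\subset Q$ lies in an interval $I\subset Q$ of the same $d$-diameter, and then $|I|\le2\eta(1)|F|$.
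By compactness and \eqref{eq:content}, we have $\mathcal{H}^p(Q,\rho)>0$.
Hence $\dim_H(\Lambda,\rho)\ge1$.
\end{proof}

For an integer $m\ge1$ and for $\beta>1$, let $S=\{0,\dots,m-1\}^{\nn}$, where two distinct sequences are at distance $\beta^{-j}$ if they first differ at the coordinate $j\ge1$.
The space $S$ is $\alpha$-regular with $\alpha=\log m/\log\beta$.
The next lemma follows from the usual slicing argument (cf.\ \cite{BT,Ha}).

\begin{lem}\label{lem:slice}
The space $\Lambda\times S$ is $(1+\alpha)$-regular and minimal.
\end{lem}
\begin{proof}
The regularity is clear.
By Lemma \ref{lem:one}, we may assume $\alpha>0$.
Suppose that $\rho$ is $\eta$-quasi-symmetric to $d$, and that $\mathcal{H}^s(\Lambda\times S,\rho)=0$ with $0<s<1+\alpha$.
Put $p=s/(1+\alpha)$.

For $\epsilon>0$, take a cover by non-empty open sets $F_i$ with $\sum_i(\di_\rho F_i)^s<\epsilon$.
Put $r_i=\di F_i>0$, and choose $z_i\in F_i$.
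By the $5r$-covering lemma, we can pass to a subfamily such that the balls $B(z_i,r_i)$ are disjoint and the balls $B_i=B(z_i,5r_i)$ cover the space.
By \eqref{eq:qs}, we have $\di_\rho B_i\le2\eta(30)\di_\rho F_i$.
By the regularity, $\sum_ir_i^{1+\alpha}$ is bounded independently of $\epsilon$.

Let $f_\epsilon(y)$ be the sum of $(\di_\rho B_i)^p$ over all $B_i$ meeting $\Lambda\times\{y\}$.
Its integral with respect to the uniform measure on $S$ is at most a constant multiple of
\[
\sum_i(\di_\rho F_i)^pr_i^\alpha\le\epsilon^{1/(1+\alpha)}\Bigl(\sum_ir_i^{1+\alpha}\Bigr)^{\alpha/(1+\alpha)}.
\]
Letting $\epsilon\to0$ along a sequence and using Fatou's lemma, we find $y$ with $\mathcal{H}^p(\Lambda\times\{y\},\rho)=0$.
This contradicts Lemma \ref{lem:one}.
\end{proof}

\subsection{Splitting the Scales}
The \emph{$k$-th block} consists of the $k$-th coordinate of $\Lambda$ and of the coordinates $j$ of $S$ with $\ell_k\le\beta^{-j}<\ell_{k-1}$.
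Let $\Lambda_o\subset\Lambda$ and $S_o\subset S$ be the sets of sequences vanishing outside the odd blocks.
Define $\Lambda_e$ and $S_e$ in the same way with the even blocks.
Since all the metrics are suprema over the coordinates, we have isometric identifications
\begin{equation}\label{eq:split}
\Lambda=\Lambda_o\times\Lambda_e,\qquad S=S_o\times S_e.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Take $L=\beta=2m$.
Then the coordinate $j$ of $S$ lies in the $k$-th block if and only if $T_{k-1}<j\le T_k$.
Let $X$ be the set of all numbers $\sum_je_jL^{-j}$ with digits $e_j\in\{0,\dots,L-1\}$ such that $e_j$ is even whenever $j$ lies in an even block.
Define $Y$ in the same way, with the restriction imposed on the odd blocks.

The map
\[
(x,y)\mapsto\sum_k\ell_kx_k+\sum_j2y_jL^{-j}
\]
sends $\Lambda_o\times S_e$ onto $X$.
To see that it is bi-Lipschitz, consider the first coordinate, in the order of decreasing scale, at which two points differ.

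If it is the coordinate $k$ of $\Lambda$ and the difference is $\Delta\ge1$, then the points are at distance $\Delta\ell_k$.
The digit at the place $T_k+1$ is at most $L-2$, so the later terms contribute at most $(1-1/L)\ell_k$.
Hence the distance of the images lies in $[\Delta\ell_k/L,2\Delta\ell_k]$.

If it is the coordinate $j$ of $S$, then the points are at distance $L^{-j}$.
The $j$-th digits differ by at least $2$, so the distance of the images lies in $[L^{-j},L^{1-j}]$.

Similarly, $Y$ is bi-Lipschitz equivalent to $\Lambda_e\times S_o$.
By \eqref{eq:split} and Lemma \ref{lem:slice}, we have
$\cdim(X\times Y)=\dim_H(X\times Y)=1+\alpha$.

The set $X$ contains the self-similar set of all numbers with only even digits, which has dimension $\alpha$.
For even $k$, the set $X$ is covered by at most $L^{T_{k-1}}m^{T_k}$ intervals of length $L^{-T_k}$.
Since $T_{k-1}/T_k\to0$, we obtain $\dim_HX=\alpha$.
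The same holds for $Y$.
As $\alpha<1$, Kovalev's theorem gives $\cdim X=\cdim Y=0$.
\end{proof}

The \emph{conformal Assouad dimension} $\cdim_A$ is defined in the same way as $\cdim$, with the Assouad dimension in place of the Hausdorff dimension (see \cite{MT}).
It is not superadditive.

\begin{prop}\label{prop:assouad}
We have
\[
\cdim_A\Lambda_o=\cdim_A\Lambda_e=\cdim_A(\Lambda_o\times\Lambda_e)=1.
\]
\end{prop}
\begin{proof}
By \eqref{eq:split}, each of the three spaces is a subspace of the $1$-regular space $\Lambda$.
This gives the upper bounds.
Each of them contains isometric copies of arbitrarily long arithmetic progressions.
Let $\rho$ be quasi-symmetric to $d$, and let $\epsilon>0$.
With respect to $\rho$, a sufficiently long progression is an $\epsilon r$-chain, where $r$ is its $\rho$-diameter.
It therefore contains at least $1/(2\epsilon)$ points at mutual $\rho$-distances at least $\epsilon r$.
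Hence the Assouad dimension with respect to $\rho$ is at least $1$.
\end{proof}

\section{Prescribed Conformal Dimensions}\label{sec:range}
We first treat the case where both factors have dimension zero.

\begin{lem}\label{lem:null}
For every $c\in\{0\}\cup[1,\infty]$, there exist non-empty compact metric spaces $E_c$ and $F_c$ of Hausdorff dimension $0$ with
\[
\cdim(E_c\times F_c)=\dim_H(E_c\times F_c)=c.
\]
\end{lem}
\begin{proof}
For $c=0$, we take one-point spaces.

For $1\le c<\infty$, choose $m$ and $\beta$ with $\alpha=c-1$.
Put $E_c=\Lambda_o\times S_o$ and $F_c=\Lambda_e\times S_e$.
By \eqref{eq:split} and Lemma \ref{lem:slice}, their product is minimal and has dimension $c$.
For even $k$, fixing the coordinates in the first $k-1$ blocks divides $E_c$ into at most $\ell_{k-1}^{-c}$ sets of diameter at most $\ell_k$.
Since $T_{k-1}/T_k\to0$, we have $\dim_HE_c=0$.
Using odd $k$, we obtain $\dim_HF_c=0$.

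For $c=\infty$, place copies of the spaces $(E_n,2^{-n}d)$, $n\ge1$, in $\ell^\infty$ so that they converge to the origin.
Let $E_\infty$ be their union together with the origin (cf.\ the telescope spaces in \cite[Section 3]{I}).
Define $F_\infty$ in the same way.
These spaces are compact and have Hausdorff dimension $0$.
Their product contains a rescaled copy of every $E_n\times F_n$, and so its conformal dimension is infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:range}]
The conditions are necessary by Theorem \ref{thm:main} and Kovalev's theorem.

Conversely, assume that they hold.
Let $M_0$ be a point, and let $M_\infty$ be the Hilbert cube.
For $1\le r<\infty$, let $M_r$ be a compact, $r$-regular minimal space given by Lemma \ref{lem:slice}.
Put
\[
X=M_a\sqcup E_c,\qquad Y=M_b\sqcup F_c,
\]
where the two parts of each union are placed at a sufficiently large constant distance.
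Then $a\le\cdim X\le\dim_HX=a$, and similarly $\cdim Y=b$.
Since $X\times Y$ contains $E_c\times F_c$, we have $\cdim(X\times Y)\ge c$.
This settles the case $c=\infty$.

If $c<\infty$, then the four parts $M_a\times M_b$, $M_a\times F_c$, $E_c\times M_b$ and $E_c\times F_c$ of $X\times Y$ have Hausdorff dimensions at most $a+b$, $a$, $b$ and $c$, respectively.
Since $a+b\le c$, we conclude that $\cdim(X\times Y)\le\dim_H(X\times Y)\le c$.
\end{proof}

\end{document}
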